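# Continuous families of complex Hadamard matrices in every large prime order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Popa conjectured that each prime order admits only finitely many inequivalent complex Hadamard matrices. Counterexamples have been known for only a handful of primes. We prove that the conjecture fails for every sufficiently large prime $p$, and that there is a family with at least $p/3$ free parameters.

## 1. Introduction

A *complex Hadamard matrix* of order $n$ is a matrix $H$ with unimodular entries and $HH^*=nI$. Two such matrices are *equivalent* if they differ by permutations and phase changes of rows and columns. The matrix is *dephased* if its first row and column consist of ones. Each equivalence class contains only finitely many dephased matrices.

An *affine family of dimension $d$* is a set of dephased Hadamard matrices $(H_{kl}e^{\mathrm iR_{kl}})$, where $R$ ranges over a $d$-dimensional space of real matrices.

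**Previous results.** Continuous families exist in every composite order. For example, Diţă's construction [2] gives an affine family of dimension $n/2-1$ for even $n$. Popa [8] conjectured that for prime $p$ there are only finitely many orthogonal pairs of maximal abelian $*$-subalgebras of $M_p(\mathbb C)$ up to isomorphism. Equivalently, there would be only finitely many inequivalent Hadamard matrices of order $p$.

This holds for $p\le5$ (Haagerup [4]). Petrescu [6] found continuous families for $p=7,13,19,31$, and order $79$ is sometimes also attributed to him. Nicoară [5] explained his examples conceptually. In December 2026, Szöllősi [9] added $p=17$, the first example with $p\equiv5\pmod 6$. To my knowledge, it was not known whether infinitely many primes admit a continuous family.

**New results.**

**Theorem 1.** For every sufficiently large $n$ there is an affine family of complex Hadamard matrices of order $n$ and dimension at least $n/3$. In particular, Popa's conjecture fails for all but finitely many primes.

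We do not compute the threshold, and the theorem says nothing about small primes such as $11$. The method does give new explicit examples.

**Theorem 2.** For every prime power $Q\equiv1\pmod4$ there is an explicit affine family of order $Q^2-Q+1$ and dimension $\binom{Q-1}2$. In particular, the prime orders $73$, $157$ and $601$ have families with $28$, $66$ and $276$ parameters.

**Method.** Our construction has parallels with Fallon and Iverson's work on conference signals [3]. They prescribe the moduli of a signal and of its Fourier transform, and then fill the spectral hole of its circulant matrix with a rank-one border. They solve the modulus equations by restricting the Fourier transform to eigenspaces of dilations.

We use many spectral dips at once, on groups of different orders. Each dip is filled by a rank-one block, and these blocks carry free phases (Section 3). The phases act in opposite pairs, as in [5, 6]. To reach every order we need signals whose spectral moduli can be adjusted freely. Splitting into even and odd functions shows that exponentials of real conference signals have this property (Section 2). Sections 4–7 arrange such signals along trees of cosets.

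## 2. Feasible profiles

Let $K$ be a finite abelian group. Expand a function on the dual group as $f(\psi)=\sum_{k\in K}\hat f(k)\psi(k)$, and let $\|f\|$ be its normalized $L^2$ norm. A probability vector $p$ on $K$, also called a *profile*, is *feasible* if $p=|\hat f|^2$ for some unimodular $f$. We then call $\hat f$ a *spectrum* for $p$.

Spectra are preserved by complex conjugation, unimodular scalars, tensor products and affine isomorphisms. In particular, they make sense on cosets. Every profile on a two-point group is feasible, using the spectrum $(\sqrt y,\mathrm i\sqrt{1-y})$. The uniform profile on a cyclic group is feasible, using a quadratic chirp.

Interiors below are taken in the hyperplane $\sum p=1$.

**Lemma 3.** Let $Q\equiv1\pmod 4$ be a prime power and let $0<(Q-1)y\le1/5$. The profile on $\mathbb F_Q$ that equals $y$ at every nonzero point is an interior point of the feasible set.

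*Proof.* Identify $\mathbb F_Q$ with its dual and let $\chi$ be the quadratic character. It is a real even conference signal: $\hat\chi(k)=\pm Q^{-1/2}$ for $k\neq0$. Put $f=e^{\mathrm i\theta\chi}$, a form going back to Björck [1]. For $k\ne0$,
$$\hat f(k)=a+\mathrm ib(k),\qquad a=\frac{1-\cos\theta}{Q},\qquad b=\hat\chi\sin\theta .$$
At $\theta=\pi/6$ we have $(Q-1)|\hat f(k)|^2>1/5$. So some $\theta\in(0,\pi/6]$ gives the required profile.

Perturb $f$ to $fe^{\mathrm i\epsilon\phi}$, with $\phi$ real and of mean zero. The derivative of $(|\hat f(k)|^2)_{k\ne0}$ is $2\mathcal D\phi$, where
$$\mathcal D\phi=\operatorname{Re}\big(\overline{\hat f}\cdot \mathrm i\,\widehat{\phi f}\big).$$
The map $\mathcal D$ preserves parity, and its domain and target both have dimension $Q-1$. By the inverse function theorem, it suffices to prove injectivity on even and on odd functions. Norms of coefficients below are taken over $k\ne0$.

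For even $\phi\neq0$ we have $\mathcal D\phi=bu-av$, where $u=\hat\phi\cos\theta+a\phi(0)$ and $v=\widehat{\phi\chi}\sin\theta$. Since $|\phi(0)|\le\sqrt Q\|\phi\|$, we get $\|u\|\ge(2\cos\theta-1)\|\phi\|$. Hence
$$\|bu\|\ge Q^{-1/2}\sin\theta\,(2\cos\theta-1)\|\phi\|>a\sin\theta\,\|\phi\|\ge\|av\|.$$

For odd $\phi\neq0$ we have $\mathcal D\phi=a\cos\theta\,(\mathrm i\hat\phi)+b\sin\theta\,(\mathrm i\widehat{\phi\chi})$. The two terms have norms $a\cos\theta\,\|\phi\|$ and $Q^{-1/2}\sin^2\theta\,\|\phi\|$, and the second is larger. ∎

**Lemma 4.** On $\mathbb Z_\mu$, the feasible set has interior points arbitrarily close to the uniform profile.

*Proof.* Fix $f(0)=1$. The autocorrelations $R(x)=\sum_u f(u+x)/f(u)$, for $x\ne0$, are linear functions of $|\hat f|^2$. The determinant of the matrix
$$\big(f(x')\,\partial R(x)/\partial f(x')\big)_{x,x'\ne0}$$
is a Laurent polynomial in the values of $f$. If all values other than $f(0)$ are set equal to a large number $\lambda$, the matrix is $\lambda I+O(1)$. So the polynomial is nonzero, and it is therefore nonzero on a dense subset of the unit torus.

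At such points, $f\mapsto|\hat f|^2$ is a local diffeomorphism onto an open set of profiles. Choose such a point near a chirp. ∎

**Lemma 5.** There is an absolute $\epsilon_0>0$ with the following property. Let $K=\mathbb F_2^2$ or $\mathbb F_2^4$, and let $0\ne e\in K$. Let $p$ be a profile with $p(k)=p(k+e)$ for $k\notin\{0,e\}$. Put $L=1-p(0)-p(e)$, and suppose that
$$L\le1/2,\qquad p(0)\ge L^2,\qquad p(e)\ge L^2 .$$
If $K=\mathbb F_2^4$, suppose also that the values off $\{0,e\}$ lie in $[\epsilon,8\epsilon]$ for some $0<\epsilon\le\epsilon_0$. Then $p$ is feasible.

*Proof.* First we show that the profile on $K/\langle e\rangle$ with values $4p(k)$ off zero is feasible. This is automatic on two points. On $\mathbb F_2^3$, take
$$g(\psi)=\exp\Big(\mathrm i\sqrt\epsilon\sum_{k\ne0}u_k\psi(k)\Big),\qquad u\in[1,6]^7 .$$
As $\epsilon\to0$, we have $|\hat g(k)|^2/\epsilon\to u_k^2$ uniformly. For small $\epsilon$, the Poincaré–Miranda theorem shows that every target in $[4,32]^7$ is attained.

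Let $g$ realize this quotient profile, normalized so that $\hat g(0)=m=\sqrt{1-2L}$. Put $f=g$ on $e^\perp$, and let $f$ be a unimodular constant $\lambda$ on the other coset of $e^\perp$. Then $|\hat f|^2=p$ off $\{0,e\}$, and the two remaining coefficients are $(m\pm\lambda)/2$.

As $\lambda$ varies, their squared moduli give every splitting of $1-L$ into two parts that are each at least $(1-m)^2/4$. This bound is at most $L^2$. ∎

## 3. Gluing

A *cell* of size $s$ is a set of indices identified with an abelian group of order $s$. We call the group elements *frequencies*. Partition the index set of a matrix into cells. A block between two cells is *flat* if its entries become unimodular when the matrix is conjugated by the direct sum of the cells' unitary Fourier matrices.

We use two kinds of flat blocks.

- **(F1)** An $s\times s'$ block with a single nonzero entry, of modulus $\sqrt{ss'}$.
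- **(F2)** An $s\times s$ block with entries $s\hat f(\kappa)$ at the positions $(\kappa,\varphi(\kappa))$ for $\kappa\in C$, and zeros elsewhere. Here $\hat f$ is a spectrum on a coset $C$, and $\varphi$ is an affine isomorphism from $C$ onto a coset.

In (F2), each transformed entry has the form $\sum_\kappa\hat f(\kappa)\psi(\kappa)\overline{\psi'(\varphi(\kappa))}$. This is a unimodular multiple of a value of $f$.

Suppose that $n=\sum_{i=0}^{T-1}\alpha_is_i$ and that $w_{ij}:=n-s_is_j>0$ for $i\ne j$. A *part of type $i$* is a matrix $M_i$ on $\alpha_i$ cells, each a copy of one group $G_i$ of order $s_i$, with the following properties.

1. All blocks of $M_i$ are flat.
2. There are disjoint sets $S_{ij}\subset G_i$ for $j\neq i$, with $|S_{ij}|=\alpha_j$. Their elements are the *reserved* frequencies.
3. $M_i$ is a direct sum. For each $j\ne i$, it has a monomial summand on the indices with frequency in $S_{ij}$, whose nonzero entries have modulus $\sqrt{w_{ij}}$. On the remaining indices it is $\sqrt n$ times a unitary.

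**Lemma 6.** If parts of all $T$ types exist, then there is an affine family of order $n$ and dimension at least $\sum_{i<j}\alpha_i\alpha_j-(T-1)$.

*Proof.* Put the $M_i$ on the diagonal, and fix $i<j$. The entries of $M_i$ on $S_{ij}$ form an $\alpha_j$-regular bipartite multigraph between row cells and column cells. Split it into perfect matchings $\pi_y$, indexed by the cells $y$ of type $j$. In the same way, split the entries of $M_j$ on $S_{ji}$ into matchings $\sigma_x$, indexed by the cells $x$ of type $i$.

Given $(x,y)$, set $x'=\pi_y(x)$ and $y'=\sigma_{x'}^{-1}(y)$. Let $a$ be the entry of $\pi_y$ in block $(x,x')$, and let $b$ be the entry of $\sigma_{x'}$ in block $(y',y)$. Complete the $2\times2$ submatrix through $a$ and $b$ to
$$\begin{pmatrix}a&\lambda\sqrt{s_is_j}\\[2pt] -\bar\lambda\,\dfrac{ab}{w_{ij}}\sqrt{s_is_j}&b\end{pmatrix},$$
where $\lambda=\lambda_{xy}$ is an arbitrary unimodular number. This submatrix is $\sqrt n$ times a unitary.

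The maps $(x,y)\mapsto(x',y)\mapsto(x',y')$ are bijections. So each of the entries $a$ and $b$ is used exactly once, and each block between the two types receives exactly one entry. After doing this for all $i<j$, the whole matrix is $\sqrt n$ times a unitary. All its blocks are flat, the new ones by (F1). Its Fourier conjugate is therefore Hadamard.

The phase $\lambda_{xy}$ multiplies block $(x,y)$, and its conjugate multiplies block $(y',x')$. This gives a space of phase matrices $R$ of dimension $\sum_{i<j}\alpha_i\alpha_j$. Dephasing kills $R$ only if $R_{kl}=u_k+v_l$ for some $u,v$. Since $R$ vanishes within each type, $u=-v$ is then constant on each type. So at most $T-1$ dimensions are lost. ∎

**Proof of Theorem 2.** Let $n=Q+(Q-1)^2$. Use $Q$ types with one cell each: one of size $Q$, and $Q-1$ of size $Q-1$. Then $w_{ij}=Q$ between two small cells, and $w_{ij}=1$ between a small cell and the large one.

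For a small cell, use the diagonal block (F2) of the signal $j\mapsto\psi(g^j)$. Here $g$ generates $\mathbb F_Q^\times$ and $\psi$ is a nontrivial additive character. The entries of this block are Gauss sums. One has modulus $1$, and the other $Q-2$ have modulus $\sqrt Q$.

For the large cell, use $e^{\mathrm i\theta\chi}$ with $\cos\theta=(\sqrt n-1)/(Q-1)$. By the formula in Lemma 3, its block has $Q-1$ entries of modulus $1$ and one of modulus $\sqrt n$. Now apply Lemma 6. ∎

## 4. Trees of cosets

A *tree* on an abelian group $G$ is a covering of $G$ by cosets, called *pieces*, built as follows. Start from $\{0\}$. Repeatedly add a piece that meets the set covered so far in exactly one point, called its *base*. No point may be used as a base twice.

The piece based at $0$ is the *root*. Points that are not bases are *leaves*. The non-base points of a piece are regarded as children of its base, which gives the usual notions of depth and of lying *below* a point. A point, and the piece based at it, count as lying below that point.

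Fix a prime $q\equiv1\pmod4$. Our pieces will be affine copies of $\mathbb F_5$, $\mathbb F_{25}$ or $\mathbb F_q$. A tree is *$h$-deep* if the path from $0$ to each leaf ends with $h$ pieces of size $5$. It is *symmetric* if it has an involution $\kappa\mapsto\kappa'$ that fixes only $0$, maps pieces affinely to pieces, and preserves bases. The involution then fixes only the root piece, so the number of pieces is odd.

**Lemma 7.** Given $q$ and $h$, there is $c>0$ with the following property. For all large $m$ there is $\beta_0$ such that $G=\mathbb F_q^2\times\mathbb F_5^{2m}$ has a symmetric $h$-deep tree with $\beta_0-10j$ pieces, for each integer $0\le j\le c|G|$.

*Proof.* For $p\in\{5,q\}$, a tree $\mathcal T$ on a group $G'$ extends to $G'\times\mathbb F_p^2$ as follows. Assign distinct leaves $u_\ell$ to the $p+1$ lines $\ell$ through the origin of $\mathbb F_p^2$, and add the pieces $\{u_\ell\}\times\ell$. At each new point $(u_\ell,x)$, attach a translate of any tree $\mathcal T_x$ on $G'$. This covers $G'\times\{x\}$.

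The extension can preserve symmetry. Choose the leaves in mirror pairs $u,u'$. Match the corresponding lines by linear isomorphisms $x\mapsto x'$, and take $\mathcal T_x=\mathcal T_{x'}$. The involution extends by $(u+g,x)\mapsto(u'+g,x')$.

The same operation with a single line shows that every $\mathbb F_5^k$ has a tree whose pieces all have size $5$.

Start with the one-piece tree on $\mathbb F_5^2$, with negation as the involution. Extend it symmetrically with $p=5$, using trees $\mathcal T_x$ whose pieces all have size $5$. At each step, include a pair of leaves of minimum depth among the $u_\ell$. After finitely many steps the tree is $h$-deep and has at least $q+1$ leaves.

From now on take $\mathcal T_x=\mathcal T$, which preserves deepness. Extend once with $p=q$, and call the resulting group $G^{(0)}$. Then extend $k$ times with $p=5$. This gives a symmetric $h$-deep tree with $b_k$ pieces on a group $G^{(k)}$.

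We claim that $G^{(k)}$ has $h$-deep trees, not necessarily symmetric, with $b_k-5j$ pieces for all $0\le j\le J_k=(25^k-1)/24$. In an extension, the $25$ trees $\mathcal T$ and $\mathcal T_x$ may be chosen independently. The six lines may also be replaced by one piece $\{u\}\times\mathbb F_5^2$, which saves five pieces. Since $J_{k+1}=25J_k+1$, the claim follows by induction.

In the last extension, from $G^{(k)}$ to $G^{(k+1)}$, use such a tree for one mirror pair $\mathcal T_x=\mathcal T_{x'}$. This gives symmetric trees with $b_{k+1}-10j$ pieces for $0\le j\le J_k$. Finally, $J_k/|G^{(k+1)}|$ is bounded below for $k\geq1$. ∎

## 5. Choice of parameters

By [2], it suffices to prove Theorem 1 for odd $n$. Choose constants in the following order. All constants implied by $O(\cdot)$ below are absolute.

1. Let $\delta_0>0$ be a sufficiently small absolute constant.

2. Choose a finite set $\mathcal Q$ of primes $q\equiv1\pmod4$ such that every large $n$ admits $t=q^2\,25^m$, with $q\in\mathcal Q$, satisfying
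$$\delta:=1-n/t^2\in[\delta_0,2\delta_0].$$
The primes $q\equiv1\pmod4$ in $[X,6X]$ will do for large $X$, because ratios of consecutive such primes tend to $1$.

3. By Lemma 3 and compactness, choose $0<\tau\le\delta_0^2$ with the following property for every $Q\in\mathcal Q\cup\{5,25\}$. A vector on $\mathbb F_Q$ with sum $1$ is feasible whenever its values off $0$ all lie within $2\tau$ of a number $y$ with $\delta_0\le(Q-1)y\le3\delta_0$.

4. Choose $h$ with $4^{-h}\le\tau/10$.

5. Choose $\Lambda\ge\tau^{-2}$ such that $\Lambda\ge1/c$ for the constant $c$ of Lemma 7, for every $q\in\mathcal Q$.

Now let $n$ be large and odd. Choose $t$ as in step 2, and choose a power of two $A=2^\nu$ with $\Lambda\le t/A<2\Lambda$.

We have $ct\ge A$, and $10j$ runs through all even residues modulo $2A$ as $j$ runs from $0$ to $A-1$. So Lemma 7 gives a symmetric $h$-deep tree on a group of order $t$ whose number $\beta$ of pieces satisfies
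$$\beta t\equiv n\pmod{2A}.\tag{1}$$
Its number of leaves, $\alpha=t-\beta$, is even.

**Target weights.** Put $y^*(0)=0$. If a piece of size $Q$ has base $\kappa$, give each of its other points the value $(y^*(\kappa)+\delta)/(Q-1)$. If $N(\kappa)$ is the number of pieces below $\kappa$, then
$$y^*(\kappa)=\sum_{\text{leaves }u\text{ below }\kappa}y^*(u)-\delta N(\kappa).\tag{2}$$
All values lie in $[0,\delta/3]$, and each piece of size $5$ divides the distance to $\delta/3$ by $4$. So the leaf values lie in $[\delta/3-\tau/10,\delta/3]$. By (2), their mean is $\bar\ell=\beta\delta/\alpha$. It follows that $\beta/\alpha=1/3+O(\delta)$.

**The four types.** Type $0$ has $s_0=t$ and $\alpha_0=\beta$. Put
$$\bar\mu=\frac{n-\beta t}{A\alpha},\qquad D=\Big\lfloor\frac{\tau t}{4A}\Big\rfloor,$$
$$\mu_1=\lfloor\bar\mu\rfloor+2D,\qquad\mu_2=\lfloor\bar\mu\rfloor-D,\qquad\mu_3=\mu_2+1,$$
and let $s_j=A\mu_j$ for $j=1,2,3$.

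By (1), $E=\alpha(\bar\mu-\mu_2)$ is an even integer. Choose an even $\alpha_1$ such that $\alpha_3=E-3D\alpha_1$ is within $3D$ of $\alpha/3$, and put $\alpha_2=\alpha-\alpha_1-\alpha_3$. Then $\alpha_1,\alpha_2,\alpha_3$ are even, and $\sum_{j\ge1}\alpha_j\mu_j=\alpha\bar\mu$. Since $D$ is bounded and $1/D=O(\delta)$, we obtain
$$\sum_{j=0}^3\alpha_j=t,\qquad\sum_{j=0}^3\alpha_js_j=n,\qquad\alpha_j=\big(\tfrac14+O(\delta)\big)t.\tag{3}$$

Substitution gives $A\bar\mu/t=1-\delta-\bar\ell$. Hence, for $j=1,2,3$,
$$\ell_j:=\frac{w_{0j}}{t^2}=1-\delta-\frac{s_j}t=\bar\ell+(\bar\mu-\mu_j)\frac At .$$
Because $(D-1)A/t\ge\tau/10$ and $3DA/t\le\tau$, every leaf $u$ satisfies
$$\ell_1\le y^*(u)\le\ell_3\le\ell_2\le\ell_1+\tau.\tag{4}$$
In particular,
$$s_j/t=1-\tfrac43\delta+O(\delta^2)\qquad(j=1,2,3),\tag{5}$$
and every $w_{ij}$ is positive.

By (3), Lemma 6 will give dimension at least $(3/8+O(\delta))n-3\ge n/3$. It remains to construct the four parts.

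## 6. The part of type 0

**Labelling the leaves.** Choose one point from each mirror pair in the root, and call everything below the chosen points the *first half*. List its $\alpha/2$ leaves in depth-first order. We give them labels $\ell(u)$, using $\ell_j$ exactly $\alpha_j/2$ times. Since $\sum_{j\geq1}\alpha_j\ell_j=\alpha\bar\ell$, the total of $\ell(u)-y^*(u)$ will be zero.

Use $\ell_1$ when the running sum of $\ell(u)-y^*(u)$ is nonnegative. Otherwise use $\ell_2$ or $\ell_3$. If one of these two supplies runs out, use the other. In that case the sum moves monotonically to zero. By (4), all running sums lie in $[-\tau,\tau]$.

Copy the labels to the mirror leaves. Let $S_{0j}$ be the set of leaves labelled $\ell_j$, so that $|S_{0j}|=\alpha_j$.

**Profiles.** Define $y(\kappa)$ by the right side of (2), with $\ell(u)$ in place of $y^*(u)$. Then $y(0)=0$ and $y(\kappa')=y(\kappa)$. The leaves below a point of the first half form an interval in the list, so $|y-y^*|\le2\tau$ everywhere.

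Give a piece with base $\kappa$ the weight $1-\delta-y(\kappa)$ at $\kappa$, and the weight $y(u)$ at each of its other points $u$. These weights sum to $1$, and they are feasible by step 3 of Section 5. The total weight at each base is $1-\delta=n/t^2$. A leaf lies in just one piece, and its weight is its label.

**Spectra.** Choose spectra $\hat f_P$ for the root and for each piece $P$ of the first half. For each chosen root point $r$, define a unimodular number $\lambda_r$ by
$$\hat f_{\rm root}(r')=\lambda_r\overline{\hat f_{\rm root}(r)}.$$
Call a piece *even* or *odd* according to its depth, the root being even. For $P$ below $r$, give the mirror piece $P'$ the spectrum
$$\hat f_{P'}(\kappa')=\pm\lambda_r\overline{\hat f_P(\kappa)},$$
with the plus sign if $P$ is even and the minus sign if $P$ is odd.

**The matrix.** Index the cells by $\mathbb Z_\beta$. Choose a bijection $d$ from the pieces to $\mathbb Z_\beta$ with $d(P')=-d(P)$. In every block $(x,x+d(P))$, put the entries $t\hat f_P(\kappa)$ at the positions $(\kappa,\kappa)$ if $P$ is even, and at $(\kappa,\kappa')$ if $P$ is odd. All blocks are flat by (F2).

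This matrix is a direct sum over the sets of frequencies $\{\kappa,\kappa'\}$. At frequency $0$ it is a scalar of modulus $\sqrt n$. On a mirror pair of leaves in $S_{0j}$ it is monomial, with entries of modulus $t\sqrt{\ell_j}=\sqrt{w_{0j}}$.

Any other $\kappa$ in the first half lies in one even piece $P_1$ and one odd piece $P_2$. Put $a=\hat f_{P_1}(\kappa)$ and $b=\hat f_{P_2}(\kappa)$, and let $z$ be the cyclic shift on $\mathbb Z_\beta$. The summand on $\{\kappa,\kappa'\}$ is
$$t\begin{pmatrix}a\,z^{d(P_1)}&b\,z^{d(P_2)}\\-\lambda_r\bar b\,z^{-d(P_2)}&\lambda_r\bar a\,z^{-d(P_1)}\end{pmatrix}.$$
Since $|a|^2+|b|^2=n/t^2$, this is $\sqrt n$ times a unitary. So we have a part of type $0$.

## 7. The parts of types 1, 2 and 3

Fix $i\in\{1,2,3\}$, and write $s=s_i$ and $\mu=\mu_i$. Note that $\Lambda/2\le\mu\le2\Lambda$. We use the group $G=\mathbb F_2^\nu\times\mathbb Z_\mu$. Its *fibres* are the sets $\mathbb F_2^\nu\times\{r\}$, each of size $A$. Fix $0\neq e\in\mathbb F_2^\nu$, and call a coset of $\langle e\rangle$ a *pair*.

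Put $\omega=n/s^2-1$. Define the *cost* of a frequency to be $\omega$ if it is unreserved, and
$$w_{ij}/s^2=1+\omega-s_j/s$$
if it is in $S_{ij}$. By (5), the cost is $\delta/3+O(\delta^2)$ on $S_{i0}$, and $5\delta/3+O(\delta^2)$ elsewhere. So all costs lie in $[\delta/4,2\delta]$, and $\omega>\delta$.

We shall cover $G$ by cosets carrying feasible profiles, again called *pieces*. Each reserved frequency will lie in one piece, with weight equal to its cost. Each unreserved frequency will have total weight $1+\omega$ or $\omega$.

### 7.1 Distributing the reserved frequencies

A *box* is a coset of size $16$ or $4$ that is a union of pairs. One pair is unreserved, and its two points are the *entrance* and the *exit*. Each other pair either lies in a single $S_{ij}$ or is unreserved. For now we specify only the contents of the boxes in each fibre. Their locations are chosen in Section 7.2.

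Set aside one frequency of $S_{i0}$ for fibre $0$. Since $\beta$ is odd and the other $\alpha_j$ are even, the remaining reserved frequencies can be paired. Pack those of $S_{i0}$ into large boxes with seven such pairs each, as far as possible, and call these boxes *pure*. Pack the remaining reserved pairs into further large boxes, padding the last with unreserved pairs.

Deal the pure boxes evenly among the fibres, and do the same with the other large boxes. Give each fibre also $\lfloor A/100\rfloor$ entirely unreserved small boxes. All other frequencies are unreserved. By (3), boxes occupy a fraction $6/7+1/25+O(\delta)$ of each fibre.

Let $\Gamma_r$ be the total cost of fibre $r$, and let $p(r)$ be its fractional part. By (3),
$$\sum_r\Gamma_r=s\omega+\sum_{j\ne i}\alpha_j(1-s_j/s)=t-s\in\mathbb Z.\tag{6}$$

**Claim.** By moving $o(s)$ pure boxes, we can make $p$ a feasible profile on $\mathbb Z_\mu$ with $0<p(r)<\omega$ for all $r$.

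*Proof.* By Lemma 4, fix an interior feasible profile $p^*$ with values in $(0,\delta_0)$. Only finitely many $\mu$ occur. It therefore suffices to bring $p(r)$ within $\gamma$ of $p^*(r)$ for all $r\ne0$, where $\gamma>0$ is small and independent of $n$. Indeed, (6) then puts $p(0)$ within $\mu\gamma$ of $p^*(0)$ and gives $\sum p=1$.

Moving a pure box from fibre $0$ to fibre $r$ changes $\Gamma_r$ by $-14t/s$ modulo $1$. By Dirichlet's approximation theorem, there are bounded positive integers $k,l$ with
$$\rho:=|14kt/s-l|<\gamma .$$
The integers $14kt$ and $ls$ are distinct for large $n$, since $A$ divides only the second. Their prime factors are bounded independently of $n$.

Pólya's theorem [7] states that the gaps between consecutive positive integers with all prime factors in a fixed finite set tend to infinity. Thus $\rho s\to\infty$.

Moving $k$ boxes at a time therefore shifts $\Gamma_r$ modulo $1$ in steps of size $\rho<\gamma$. Any target is reached to within $\gamma$ after moving at most $k\lceil1/\rho\rceil=o(s)$ boxes. Fibre $0$ has enough, since it starts with at least $A/60$ pure boxes. ∎

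After these moves, boxes occupy at most $0.95A$ frequencies of each fibre.

### 7.2 A chain in each fibre

We arrange fibre $r$ as a chain of items, each having an entrance and an exit. The *state* $y$ is the weight still needed at the current exit.

The chain starts with one frequency, and $y$ is its cost. In fibre $0$ this is the frequency set aside above. In the other fibres it is unreserved.

To append an item, join the current exit to the new entrance by a two-point piece with weights $(y,1-y)$. Any two points of a fibre form a coset, so this is always possible. The entrance then needs a further $y+\omega$ to reach $1+\omega$. There are three kinds of item.

- **Single.** This is one unreserved frequency, which is both entrance and exit. The new state is $y+\omega$.

- **Box.** Let $L$ be the total cost of its frequencies other than the entrance and exit. The box is one piece. It has weight $y+\omega$ at the entrance and $1-y-\omega-L$ at the exit, and each other frequency has its cost as weight. The new state is $y+L+2\omega$. If this is at most $1$, then the entrance and exit weights are at least $\omega\geq(28\delta)^2\ge L^2$. The piece is then feasible by Lemma 5.

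- **Wrap.** This is used when $y\in I:=[1-4\omega,1-3\omega)$. It consists of three unreserved pairs: $\{\text{entrance},u\}$, a middle pair, and $\{v,\text{exit}\}$. Put $x=(1-2\omega-y)/2\in(\omega/2,\omega]$. The first two pairs form one piece, and the last two form another. Their weights are
$$(y+\omega,\ \omega,\ x,\ x)\qquad\text{and}\qquad(\omega-x,\ \omega-x,\ \omega,\ 1-3\omega+2x).$$
Both are feasible by Lemma 5. The new state is $y+6\omega-1\in[2\omega,3\omega)$.

At every stage, the state equals the total cost so far minus the number of wraps.

Append items by the following rule. If $y\in I$, append a wrap. Otherwise, append an unused box if one keeps the state below $1-3\omega$. Failing that, append a single. The state then always lies in $(0,1-3\omega)$.

*All boxes get used.* A box costs at most $32\delta$. While boxes remain, singles are therefore used only when $y\ge1-3\omega-32\delta$, so at most $33$ occur before each wrap. A chain on $N$ frequencies has at most $2\delta N$ wraps. Up to the placement of the last box, we thus have
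$$N\le0.95A+40(2\delta N+1),$$
and hence $N\le0.96A$.

*The chain can end at exactly $A-4$ frequencies.* Put $y_\infty=1-4\omega+p(r)\in I$. Once the boxes are used, suppose that $k$ of these $A-4$ frequencies remain. Then
$$y+k\omega\equiv\Gamma_r-4\omega\equiv y_\infty\pmod1 .$$
This is impossible when $y\in I$ and $1\le k\le5$, because then $0<y+k\omega-y_\infty<6\omega$. So a wrap never overshoots, and we reach $k=0$ with $y=y_\infty$.

Use the last four frequencies for a *cap*, which is the first piece of a wrap. Each point of its middle pair has weight $x=\omega-p(r)/2$.

*Locations.* Fix subgroups $\langle e\rangle\subset K_4\subset K_{16}$ of $\mathbb F_2^\nu$, of orders $2,4,16$. Place the large boxes on cosets of $K_{16}$, and then the small boxes on cosets of $K_4$. What remains is a union of pairs. Any two pairs form a coset, so the wraps and the cap can be placed. The singles and the starting frequency fill the rest. Translate within the fibre so that the cap's middle pair is $\langle e\rangle\times\{r\}$.

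Finally, add one *central piece* $\langle e\rangle\times\mathbb Z_\mu$, with weight $p(r)/2$ at both of its points in fibre $r$. It is feasible as a tensor product. All total weights are now as announced.

### 7.3 Colours and spikes

Colour the central piece red, and colour the pieces alternately blue and red along each chain, starting from the cap. Pieces that meet then have different colours.

For each unreserved frequency of total weight $\omega$, add a *spike* of weight $1$.

- If the frequency lies in one piece, its spike is *plain* and has the colour opposite to that piece.
- The other such frequencies form the middle pairs of the wraps and caps. The two spikes of a middle pair are *twins*. They take the colour of the first piece of the wrap, or of the cap, which we call their *host*.

Every piece and every spike has total weight $1$. So the number of pieces and spikes together is
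$$s(1+\omega)-\sum_{j\ne i}\alpha_js_j/s=\alpha_i .$$

We need exactly $\alpha_i/2$ of each colour. A small box can be realized in three ways without affecting anything else:

1. as one piece with two plain spikes;
2. as four singles joined by three two-point pieces;
3. as one piece hosting twin spikes on its inner pair.

Each option has three objects. The number of them having the colour of the box is $1$, $2$ and $3$ respectively.

Use option 2 everywhere at first. The numbers of red and blue pieces differ by at most $\mu+1$, and there are $O(\delta s)$ spikes. There are $\mu\lfloor A/100\rfloor$ small boxes, and each can change the red count by $+1$ or $-1$. Since $\delta_0$ is small and $\alpha_i$ is even, we can make both counts equal to $m=\alpha_i/2$.

### 7.4 The matrix

Number the objects of each colour by $\mathbb Z_m$, so that the twins of a host numbered $d$ are numbered $d\pm1$. Choose a spectrum for every piece. Let $z$ be the cyclic shift on $\mathbb Z_m$, and let $E_{\kappa,\kappa'}$ denote the matrix units on $G$.

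Define matrices $X$ and $Y$ on $\mathbb Z_m\times G$ by summing the following terms over the red and the blue objects respectively.

- A piece numbered $d$ contributes $z^d\otimes\operatorname{diag}(\text{its spectrum})$.
- A plain spike at $\kappa$ numbered $d$ contributes $z^d\otimes E_{\kappa,\kappa}$.
- Twins on $\{\kappa,\kappa+e\}$ with host $d$ contribute $z^{d+1}\otimes E_{\kappa,\kappa+e}+\lambda z^{d-1}\otimes E_{\kappa+e,\kappa}$.

In the last case, let $a,a'$ be the host's spectral values on the pair. They have equal nonzero modulus, and we take $\lambda=-a'/\bar a$. On this pair, the matrix of the host's colour is
$$z^d\begin{pmatrix}a&z\\\lambda z^{-1}&a'\end{pmatrix},$$
which is $\sqrt{1+|a|^2}$ times a unitary.

Both $X$ and $Y$ are thus direct sums over the twin pairs and the remaining single frequencies. On each summand they are scalar multiples of unitaries, possibly zero, and $XX^*+YY^*$ equals the total weight times $I$. Put
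$$M_i=s\begin{pmatrix}X&Y\\-\tilde Y&\tilde X\end{pmatrix},$$
where $\tilde X=X^*$ and $\tilde Y=Y^*$, apart from the following change on twin pairs.

On a pair with red twins, $Y=bz^{d'}\Delta$ for some $b\ge0$ and some constant diagonal $2\times2$ unitary $\Delta$. There we set $\tilde X=\Delta^*X^*\Delta$. On a pair with blue twins, we do the same with $X$ and $Y$ exchanged.

This change affects only the phases of spike entries. Each block of $M_i$ comes from exactly one piece or spike, so it is flat by (F1) or (F2).

On every summand we have $X\tilde Y^*=Y\tilde X^*$. At a single frequency this holds because $X$ and $Y$ commute. On a twin pair it holds by the choice of $\Delta$. Hence $M_iM_i^*=s^2(1+\omega)I=nI$ on the unreserved frequencies.

At a frequency in $S_{ij}$, one of $X,Y$ vanishes and the other is a multiple of a power of $z$. So $M_i$ is monomial there, with entries of modulus $\sqrt{w_{ij}}$.

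Thus $M_i$ is a part of type $i$. All four parts exist, and Lemma 6 completes the proof of Theorem 1. ∎
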